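\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{The ground states of a planar type I superconductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\maketitle

\begin{abstract}
We determine all entire local minimizers of the magnetic Ginzburg-Landau
(Abelian Higgs) energy on $\R^2$, for every coupling constant $\lambda<1$.
Nothing is assumed about energy, flux, symmetry or behaviour at infinity.
The minimizers are the vacuum, the $n$-vortices, the normal states whose field
is at least the thermodynamic critical field, and the flat
normal/superconducting wall. In particular, a type I superconductor has no
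mixed ground state, and the analogue of De Giorgi's conjecture holds for its
minimizing interfaces in the plane.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper classifies the ground states of the Ginzburg-Landau energy
\begin{equation}\label{eq:E}
 E(u;\Omega)=\int_\Omega e,\qquad
 e=\frac12\Big\{|\nabla_A\psi|^2+B^2+\frac{\lambda}{4}(1-|\psi|^2)^2\Big\},
\end{equation}
in the type I regime $0<\lambda<1$. Here $u=(\psi,A)$ consists of fields
$\psi:\R^2\to{\bf C}$ and $A:\R^2\to\R^2$ of class $H^1_{loc}$,
$\nabla_A=\nabla-iA$, and $B=\curl A$. We write
\[
 \rho=|\psi|,\qquad s=\tfrac12(1-\rho^2),\qquad
 j=\Im(\bar\psi\nabla_A\psi),\qquad \nabla^\perp=(-\partial_2,\partial_1).
\]
The Euler-Lagrange equations are
\begin{equation}\label{eq:GL}
 -\Delta_A\psi=\lambda s\psi,\qquad j=-\nabla^\perp B .
\end{equation}
The energy is unchanged by gauge transformations, by rigid motions, and by the
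conjugation $(\psi,A)\mapsto(\bar\psi,-A)$. We call these the {\em symmetries}.

A sample in a magnetic field carries a flux proportional to its area, so the
states seen in its interior need not have finite energy. We therefore call $u$ a
{\em ground state} if $E(u;D)\le E(u';D)$ for every disc $D$ and every $u'$
which equals $u$ outside a compact subset of $D$. Such perturbations preserve
the flux. Hence the definition is the same in the presence of a constant applied
field, whatever its strength.

Four kinds of solutions of (\ref{eq:GL}) are classical. The {\em vacuum} is
$(1,0)$. The {\em normal states} have $\psi\equiv0$ and constant $B$. The
{\em $n$-vortex} is the rotationally symmetric solution of degree $n$. The
{\em wall} depends on $x_1$ only, and joins the vacuum to the normal state whose
field is the {\em thermodynamic critical field}
\[
 H_c=\sqrt\lambda/2 .
\]
Vortices and the wall are described in section~\ref{sec:sol}. Our result is the
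following.

\begin{thm}\label{thm:main}
Let $0<\lambda<1$. Up to symmetries, the ground states are exactly
\begin{enumerate}
\item the vacuum,
\item the $n$-vortices, $n\ge1$,
\item the normal states with $B\ge H_c$,
\item the wall.
\end{enumerate}
\end{thm}

The range of $\lambda$ is optimal. For $\lambda=1$ all the multi-vortex solutions
of Taubes \cite{t1} are ground states, and for $\lambda>1$ the $n$-vortex is
unstable when $n\ge2$ \cite{gs}.

Theorem~\ref{thm:main} describes the interior of every large sample, for any
boundary condition and any constant applied field.

\begin{cor}\label{cor:local}
Given $0<\lambda<1$ and $M,L,\epsilon>0$, there is $R$ with the following
property. Let $u$ minimize $E$ in a disc of radius $R$ among configurations with
its boundary values, and let $|\psi|\le1$ and $|B|\le M$ there. Then, in a
suitable gauge, $u$ is within $\epsilon$ of one of the ground states in
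theorem~\ref{thm:main}, in the $C^2$ norm on the concentric disc of radius $L$.
\end{cor}

Gustafson and Sigal \cite{gs} proved the conjecture of Jaffe and Taubes \cite{jt}
that every $n$-vortex is linearly stable when $\lambda<1$. Global minimality of
the $1$-vortex was proved by Rivi\`ere \cite{r} for large $\lambda$, and
recently by Murakami \cite{m2} for all $\lambda$. The wall was constructed in
\cite{chmo}, and vortices of large degree are analysed in \cite{as}. At
$\lambda=1$, solutions of finite energy were classified by Taubes \cite{t2}, and
stable solutions with growth bounds in higher dimensions by Badran \cite{ba}.
These results all assume a symmetry or a bound on the energy.

Without the magnetic field, the counterpart of theorem~\ref{thm:main} is due to
Sandier \cite{sa} and Mironescu \cite{mi}. It has been extended by Liu and Zhao
\cite{lz} to stable solutions whose modulus tends to one. The statement about
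the wall is the counterpart of De Giorgi's conjecture for the Allen-Cahn
equation, see \cite{gg,sv}. The scalar proofs rest on a maximum principle which
(\ref{eq:GL}) does not have.

The main point of theorem~\ref{thm:main} is the case of infinite energy. There
one must exclude all infinite arrays of vortices, all patterns of normal domains,
and all curved interfaces. We do not treat stable solutions which are not
minimizing, nor the ground states for $\lambda>1$. In particular, the question
whether the $\pm1$-vortices are the only nontrivial stable solutions of finite
energy for $\lambda>1$ is not settled here.

The paper is arranged as follows. Section~\ref{sec:sol} contains a priori bounds
for arbitrary entire solutions, and an estimate on the wall profile.
Section~\ref{sec:cal} introduces our two tools, a family of calibrations and a
gluing lemma. The calibrations extend Bogomolny's identity \cite{b}, which was
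used for type I materials in \cite{cos}, and they reduce the wall to a scalar
functional of the kind studied in \cite{mo}. Section~\ref{sec:fin} treats finite
energy. As in \cite{m2} we bound the magnetic energy in terms of $\rho$ and then
rearrange. The radial problem that results is handled by a comparison of mass
concentrations in the spirit of \cite{ta}. In section~\ref{sec:inf} we show that
a ground state of infinite energy contains arbitrarily large normal regions.
These act as a reservoir of flux, and select an external field $H\ge H_c$. The
case $H=H_c$ leads to the wall, and occupies section~\ref{sec:crit}.

Throughout, $0<\lambda<1$. We denote by $D_r(x)$ the disc of radius $r$ about
$x$, with $D_r=D_r(0)$ and $C_r=\partial D_r$, and by $\vartheta$ the polar
angle. Constants $c,C>0$ may depend on $\lambda$ and on the solution under study.

\section{Entire solutions}\label{sec:sol}

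\subsection{A priori bounds}

A ground state solves (\ref{eq:GL}), so it is real-analytic in a Coulomb gauge.
Put
\[
 J=\Im(\overline{\nabla_{A,1}\psi}\,\nabla_{A,2}\psi),\qquad
 q=(\nabla_{A,1}+i\nabla_{A,2})\psi .
\]
For any configuration, $|q|^2=|\nabla_A\psi|^2-2J$ and $\curl j=2J-\rho^2B$. For a
solution it follows that
\begin{equation}\label{eq:sB}
 \Delta s=\lambda\rho^2s-|\nabla_A\psi|^2,\qquad \Delta B=\rho^2B-2J,
\end{equation}
and, where $\rho>0$,
\begin{equation}\label{eq:rB}
 \Delta\rho=\rho^{-3}|\nabla B|^2-\lambda s\rho,\qquad
 \nabla\cdot(\rho^{-2}\nabla B)=B .
\end{equation}
The next bound is well known for solutions of finite energy \cite{jt}.

\begin{lemma}\label{lem:bound}
Every entire solution has $\rho\le1$. Either it is a normal state, or
$|B|\le s$ everywhere.
\end{lemma}
{\em Proof:}
By Kato's inequality, $w=(\rho-1)_+$ satisfies $\Delta w\ge\frac\lambda2w^3$ on
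$\R^2$. Hence $w=0$ by the Keller-Osserman lemma \cite{br}.

Let $\beta=B-s$. From (\ref{eq:GL}) and (\ref{eq:sB}),
\begin{equation}\label{eq:beta}
 \partial_1\beta+i\partial_2\beta=\bar\psi q,\qquad
 \Delta\beta=|q|^2+\rho^2\big(\beta+(1-\lambda)s\big).
\end{equation}
Thus $\Delta\beta\ge|\nabla\beta|^2+\rho^2\beta$ where $\beta>0$. So
$(1-e^{-\beta})_+$ is a bounded subharmonic function on the plane, and is
constant. If the constant is positive, then $\psi\equiv0$ by (\ref{eq:beta}), and
$B$ is constant by (\ref{eq:GL}). Otherwise $B\le s$. Conjugation gives
$-B\le s$. $\Box$

\medskip
By elliptic estimates in local Coulomb gauges, all covariant derivatives of
$\psi$ and all derivatives of $B$ are bounded. Every sequence of translates of an
entire solution therefore has a subsequence which converges in $C^\infty_{loc}$,
in suitable gauges, to an entire solution.

\begin{lemma}\label{lem:decay}
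Let $u$ be an entire solution, $R\ge1$ and $\delta>0$.
\begin{enumerate}
\item If $\rho\ge\frac12$ in $D_R(x)$, then
$s+|B|+|\nabla_A\psi|\le Ce^{-cR}$ at $x$.
\item If $B\ge\frac\lambda2+\delta$ in $D_R(x)$, then
$\rho+|\nabla B|+|\nabla_A\psi|\le Ce^{-cR}$ at $x$, where $c$ and $C$ depend on
$\delta$.
\end{enumerate}
\end{lemma}
{\em Proof:}
In the first case, the equation for $B$ in (\ref{eq:rB}) has bounded drift and a
mass term bounded below. An exponential barrier gives the decay of $B$, and hence
of $\nabla B$. The same barrier argument then applies to $w=1-\rho$, since
$-\Delta w+\frac\lambda2\rho(1+\rho)w=\rho^{-3}|\nabla B|^2$.

In the second case, for real $\eta$ with compact support,
\[
 \int B\eta^2\rho^2\le\int|\nabla_A(\eta\psi)|^2
 =\int(\lambda s\eta^2+|\nabla\eta|^2)\rho^2 .
\]
Use $\lambda s\le\lambda/2$, take $\eta(y)=(e^{c(R-|y-x|)}-1)_+$ with $c$ small,
and apply elliptic estimates. $\Box$

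\medskip
Since $H_c>\lambda/2$, the second case applies near every normal state with
$B\ge H_c$.

\subsection{The vortices and the wall}

For $n\ge1$ consider the fields $\psi=f(r)e^{in\vartheta}$,
$A=(n-\Gamma(r))\nabla\vartheta$, with $f\ge0$ and $\Gamma(0)=n$. Their magnetic
field is $B=-\Gamma'/r$. Bogomolny's identity gives their energy as
\begin{equation}\label{eq:rad}
 E=\pi n+\pi\int_0^\infty\Big\{\Big(f'-\frac{f\Gamma}{r}\Big)^2+(B-s)^2
 -(1-\lambda)s^2\Big\}\,r\,dr .
\end{equation}
The minimum $E_n$ of the energy over such fields is attained, and a minimizer is
a smooth solution with $f>0$ on $(0,\infty)$ \cite{bc}. The minimizer is unique
\cite{m1}, and we call it the $n$-vortex. We set $E_0=0$.

The wall is $\psi=f(x_1)$, $A=(0,-b(x_1))$. Its magnetic field is $h=-b'$, and
\begin{equation}\label{eq:wall}
 f''=b^2f-\lambda sf,\qquad b''=f^2b .
\end{equation}
We use the following result, rescaled to our units.

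\begin{thm}[Existence of the wall; \cite{chmo}]
The system (\ref{eq:wall}) has a solution with $0<f<1$, $f'>0$, $b>0$ and $h>0$,
such that $(f,h)\to(0,H_c)$ at $-\infty$ and $(f,b,h)\to(1,0,0)$ at $+\infty$.
\end{thm}

We normalize it by $f(0)=\frac12$. By lemma~\ref{lem:decay} it converges
exponentially at both ends.

\subsection{An estimate on the wall profile}

The corresponding inequality for vortices is proposition~1 of \cite{gs}, and we
follow its proof.

\begin{lemma}\label{lem:wall}
The wall satisfies $f'>fb$ and $\lambda s^2-h^2=f'^2-f^2b^2>0$.
\end{lemma}
{\em Proof:}
The equality is the first integral of (\ref{eq:wall}). The function $q=f'-fb$
tends to zero at both ends, and $q'+bq=f(h-\lambda s)$. Differentiating once more,
we find that at a critical point of $q$
\[
 q''=\big(h+bf'/f+f^2\big)q-(1-\lambda)f^2f' .
\]
Hence $q$ has no non-positive minimum. $\Box$

\section{Calibrations and gluing}\label{sec:cal}

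\subsection{A family of null Lagrangians}

Given a measurable function $\theta:[0,1]\to[0,1]$, let
\[
 K(t)=\int_t^1\theta(\tau)\tau\,d\tau .
\]
Thus $0\le K(\rho)\le s$ and $0\le K(0)-K(\rho)\le\rho^2/2$. For a configuration
with $\rho\le1$ we have, with $\theta$ and $K$ evaluated at $\rho$,
\begin{equation}\label{eq:null}
 \theta J+KB=K(0)B+\curl\Big(\frac{K(0)-K}{\rho^2}\,j\Big),
\end{equation}
\begin{equation}\label{eq:sq}
 e-\theta J-KB=\frac12\Big\{(1-\theta^2)|\nabla\rho|^2+\lambda s^2-K^2
 +\Big|\frac j\rho-\theta\nabla^\perp\rho\Big|^2+(B-K)^2\Big\}.
\end{equation}
Where $\rho>0$, both follow from $J=\nabla^\perp\rho\cdot j/\rho$ and
$\curl(j/\rho^2)=-B$. This proves (\ref{eq:null}) for smooth $\theta$ vanishing
near $0$, and the general case follows by bounded convergence. (On $\{\rho=0\}$ we
have $\nabla_A\psi=0$ a.e., and we set $j/\rho=0$.)

We single out two choices. The first is $\theta\equiv\sqrt\lambda$. For
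$H\ge H_c$ and $\delta=H-H_c$, it gives the density
\begin{align}
 g_H&=e-HB-H_c\curl j+\tfrac12(H^2-H_c^2)\nonumber\\
 &=\tfrac12(1-\sqrt\lambda)|\nabla_A\psi|^2+\tfrac12\sqrt\lambda\,|q|^2
 +\tfrac12(B-\sqrt\lambda s-\delta)^2+\delta H_c\rho^2 .\label{eq:gH}
\end{align}

The second is adapted to the wall. Define $\theta$ by $\theta(f)=fb/f'$. By
lemma~\ref{lem:wall}, $0<\theta<1$ on $(0,1)$. Moreover $K(f)=h$ and $K(0)=H_c$,
and $W=\lambda s^2-K^2$ satisfies
\[
 0<W\le C\min\{\rho^2,(1-\rho)^2\}\quad\mbox{for }0<\rho<1 .
\]
Let $g$ be the density (\ref{eq:sq}) for this $\theta$, and put
\[
 \Lambda(t)=\int_0^t\sqrt{(1-\theta^2)W}\,d\tau,\qquad \sigma=\Lambda(1).
\]
Then $g\ge|\nabla\Lambda(\rho)|$. For a unit vector $\nu$, the {\em excess
density} $\xi_\nu=g-\nu\cdot\nabla\Lambda(\rho)$ is
\begin{equation}\label{eq:xi}
 \xi_\nu=\frac12\Big\{\big|\sqrt{1-\theta^2}\,\nabla\rho-\sqrt W\,\nu\big|^2
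 +\Big|\frac j\rho-\theta\nabla^\perp\rho\Big|^2+(B-K)^2\Big\}.
\end{equation}
On the wall, $\xi_{e_1}=0$ and $\int g\,dx_1=\sigma$.

With the notation
\[
 N=\rho^2+(B-H)^2,\qquad S=(1-\rho)^2+B^2,
\]
and with $H=H_c$ in the last bound, we have for $\rho\le1$
\begin{equation}\label{eq:upper}
 e\le C(|\nabla_A\psi|^2+S),\quad g_H\le C(|\nabla_A\psi|^2+N),\quad
 \tfrac12\xi_\nu\le g\le C(|\nabla_A\psi|^2+\min\{N,S\}).
\end{equation}

\begin{prop}\label{prop:easy}
The vacuum, the normal states with $B\ge H_c$, and the wall are ground states.
\end{prop}
{\em Proof:}
Truncating $\rho$ at $1$ does not increase the energy. The densities $e$, $g_H$
and $\xi_{e_1}$ are non-negative, and differ from each other by constants and
divergences. They vanish on the vacuum, on the normal state with $B=H$, and on the
wall, respectively. $\Box$

\subsection{A gluing lemma}

The {\em trace} of a configuration on a curve is the pair $(\psi,A_\tau)$, where
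$\tau$ is the unit tangent. Lipschitz configurations with matching traces can be
joined. The result can be mollified with convergence of the energy, so it is an
admissible perturbation.

A {\em competitor of charge $k$} for $u$ in a disc $D$ is a configuration on $D$
whose trace on $\partial D$ is the transform of the trace of $u$ by a gauge
transformation of degree $k$. Its flux through $D$ exceeds that of $u$ by $2\pi k$.
If $k=0$ the gauge transformation extends to $D$. So a ground state has no
competitor of charge zero with less energy.

\begin{lemma}\label{lem:glue}
Let $H\in\R$ and $r\ge10$. Let $u^+$ and $u^-$ be traces on $C_r$ and $C_{r-1}$,
regarded as functions of the angle, with $|\psi^\pm|\le1$ and
$|\nabla_{A,\tau}\psi^\pm|\le C_0$. Put
\[
 \mu=\min\{|\psi^+|^2+|\psi^-|^2,\ (1-|\psi^+|)^2+(1-|\psi^-|)^2\},
\]
\[
 T=\oint_{C_r}\big(|\nabla_{A,\tau}\psi^+|^2+|\nabla_{A,\tau}\psi^-|^2+\mu\big).
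\]
There is a configuration on $D_r\setminus D_{r-1}$ with $\rho\le1$, with inner
trace $u^-$, with outer trace gauge equivalent to $u^+$, and with
\[
 \int\big(|\nabla_A\psi|^2+\min\{N,S\}\big)\le C(1+T).
\]
The constant depends only on $C_0$ and $H$. If $\psi^-\equiv0$ the minimum can be
replaced by $N$, and if $|\psi^-|\equiv1$ it can be replaced by $S$.
\end{lemma}
{\em Proof:}
Divide the circle into arcs of length between $1$ and $2$. Call an arc
{\em normal} if $|\psi^\pm|\le\frac14$ on it, {\em superconducting} if
$|\psi^\pm|\ge\frac34$ on it, and {\em bad} otherwise. A bad arc contains a point
where $\mu\ge\frac1{16}$, so there are at most $CT$ of them. Declare one further
arc bad. Each maximal run of the remaining arcs is then an interval, and consists
of arcs of one kind. We take the radial component of $A$ to be zero over these
runs.

On a superconducting run, choose gauges in which $\psi^\pm>0$. Then
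$|A^\pm_\tau|\le\frac43|\nabla_{A,\tau}\psi^\pm|$. Interpolate $\psi$ and
$A_\tau$ linearly in the radius.

On a normal run, choose gauges in which both $A^\pm_\tau$ are the traces of
$\frac12H|x|^2\nabla\vartheta$, and use this potential throughout. Let $\psi$ go
linearly from $\psi^\pm$ to zero at the middle circle. In both cases the cost is
bounded by $C$ times the contribution of the run to $T$.

Extend the gauges over the bad arcs. On the radial sides of the bad cells, where
the trace is not yet defined, let $A_\tau=0$ and interpolate $\psi$ linearly. By
letting the outer gauge wind on a bad arc, we can put the circulation of $A$
around its cell in $[0,2\pi)$. A gauge transformation of degree zero on the
boundary of the cell then makes $A_\tau$ a bounded constant, and makes $\psi$
Lipschitz with a bounded constant. Such data extend to the cell at bounded cost.

Finally, undo the inner gauge change by a gauge transformation of the annulus
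depending only on the angle. For the last assertion, note that only one kind of
run occurs. $\Box$

\section{Ground states of finite energy}\label{sec:fin}

\subsection{Reduction to a radial problem}

Let $u$ be locally Lipschitz, with $\rho\le1$, with $|\nabla_A\psi|$ bounded, and
with a zero set of measure zero. Suppose that $s$, $B$ and $\nabla_A\psi$ decay
exponentially, and that $\psi$ has degree $n\ge1$ at infinity, so that
$\int B=2\pi n$.

Let $1-f(|x|)$ be the symmetric decreasing rearrangement of $1-\rho$. Then $f$ is
Lipschitz and non-decreasing, $f(0)=0$, and $f>0$ on $(0,\infty)$. Integrate
(\ref{eq:sq}), use (\ref{eq:null}), drop the last two squares, and apply the
P\'olya-Szeg\H o inequality to $\int_\rho^1\sqrt{1-\theta^2}$. For every $\theta$
we obtain
\begin{equation}\label{eq:dual}
 E(u;\R^2)\ge{\cal D}(\theta):=2\pi nK(0)
 +\pi\int_0^\infty\big\{(1-\theta^2)f'^2+\lambda s^2-h^2\big\}\,r\,dr .
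\end{equation}
In this formula, and until the end of section~\ref{sec:comp}, $\theta$ stands for
$\theta(f)$, $s=\frac12(1-f^2)$, and $h=K(f)$.

The functional ${\cal D}$ is concave and weakly upper semicontinuous on the set of
$\theta$ with values in $[0,1]$, which is weak-$*$ compact. Fix a maximizer, and
put
\[
 G(r)=n-\int_0^rh\,t\,dt,\qquad P=s-h=\int_r^\infty(1-\theta)ff'\,dt\ \ge0 .
\]
The first variation of ${\cal D}$ in a direction $\varphi$ is
$2\pi\int\varphi(f)f'(fG-\theta rf')\,dr$. Hence, a.e.\ on $\{f'>0\}$, $\theta$ is
the point of $[0,1]$ nearest to $fG/(rf')$.

We claim that $G\ge0$. If not, then $\theta f'=0$ on the half-line where $G<0$. So
$h=0$ there, and $G$ is constant there, which is absurd. Therefore
\begin{equation}\label{eq:kkt}
 0\le G\le n,\qquad \theta rf'\le fG,\qquad (1-\theta)f'(fG-\theta rf')=0 .
\end{equation}
It follows that
\[
 n\big(\tfrac12-K(0)\big)=nP(0)=-\int_0^\infty(PG)'\,dr
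 =\int_0^\infty\{\theta(1-\theta)f'^2+Ph\}\,r\,dr ,
\]
and so
\begin{equation}\label{eq:D}
 {\cal D}(\theta)=\pi n+\pi\int_0^\infty
 \big\{(1-\theta)^2f'^2+P^2-(1-\lambda)s^2\big\}\,r\,dr .
\end{equation}

\subsection{Comparison with the $n$-vortex}\label{sec:comp}

\begin{prop}\label{prop:comp}
For the maximizing $\theta$, we have ${\cal D}(\theta)\ge E_n$.
\end{prop}
{\em Proof:}
We construct a radial field $(\sqrt z,\Gamma)$ for which the two squares in
(\ref{eq:rad}) are no larger than those in (\ref{eq:D}), while
$\tilde s=\frac12(1-z)$ is more concentrated than $s$.

{\em Construction.} Fix a large $R$. For $\gamma\in[0,n]$, solve backwards from
$r=R$ the system
\begin{equation}\label{eq:ode}
 z'=\frac{2z\Gamma}{r}+(1-\theta)(f^2)'\min\{1,z/f^2\},\qquad
 \Gamma'=-rk,\qquad k:=\tilde s-P,
\end{equation}
with $z(R)=1-2P(R)$ and $\Gamma(R)=\gamma$. The right side is locally Lipschitz in
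$(z,\Gamma)$, and $z$ stays positive. We have $k(R)=0$ and
\[
 k=h+\tfrac12(f^2-z),\qquad k'=-\frac{z\Gamma}{r}+(1-\theta)ff'(1-z/f^2)_+ .
\]
For $\gamma=0$ the solution is $k=\Gamma=0$. Let $\gamma>0$, and consider an
interval $(r_1,R]$ on which $\Gamma>0$. Wherever $k<0$ we have $z>f^2$, and so
$k'<0$. Since $k(R)=0$, this forces $k\ge0$ on the interval, and then
$\Gamma\ge\gamma$ there.

Thus the solution exists on $(0,R]$, with $0<z\le1$ and $0\le k\le\frac12$. The
value $\Gamma(0)$ depends continuously on $\gamma$. It is $0$ for $\gamma=0$, and
at least $n$ for $\gamma=n$. Choose $\gamma$ so that $\Gamma(0)=n$. From
$z'\ge2z\Gamma/r$ we get $z=O(r^{2n})$. For $r>R$ put $z=1-2P$ and
$\Gamma=\gamma(R+1-r)_+$.

On $(0,R)$, the magnetic field of the new configuration is $k=\tilde s-P$, and
$\tilde f=\sqrt z$ satisfies
\[
 0\le\tilde f'-\tilde f\Gamma/r
 =(1-\theta)f'\min\{f/\tilde f,\tilde f/f\}\le(1-\theta)f' .
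\]
On $(R,\infty)$ we have $0\le\tilde f'\le f'$ and $0\le\tilde s\le s$, so this
range contributes $o(1)$ to (\ref{eq:rad}) as $R\to\infty$. Hence
\begin{equation}\label{eq:almost}
 E_n\le{\cal D}(\theta)-\pi(1-\lambda)\int_0^R(\tilde s^2-s^2)\,r\,dr+o(1).
\end{equation}

{\em Concentration.} Let $m=G-\Gamma$. Then $m(0)=0$, $|m|\le n$, and
$m'=r(\tilde s-s)=\frac r2(f^2-z)$. Where $m<0$ and $z>f^2$, (\ref{eq:kkt}) gives
\[
 (z-f^2)'=\frac{2z\Gamma}{r}-2\theta ff'\ge\frac{2f^2|m|}{r},\qquad m'<0 .
\]
So these two conditions, once met, persist up to $r=R$. If $m(r_0)<0$, they are met
at some point before $r_0$, by the mean value theorem. Integrating from $r_0$ to
$R$, we find
\[
 2f(r_0)^2|m(r_0)|\log(R/r_0)\le1 .
\]
Thus the negative part $m_-$ tends to zero pointwise as $R\to\infty$. By dominated
convergence,
\[
 \int_0^R(\tilde s^2-s^2)\,r\,dr\ge2\int_0^Rsm'\,dr
 \ge-2ns(R)-2\int_0^Rff'm_-\,dr\longrightarrow0 .
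\]
Now let $R\to\infty$ in (\ref{eq:almost}). $\Box$

\subsection{Completion of the proof for finite energy}

\begin{prop}\label{prop:fin}
Up to symmetries, the ground states of finite energy are the vacuum and the
$n$-vortices.
\end{prop}
{\em Proof:}
To see that the $n$-vortex is a ground state, it is enough to consider smooth
perturbations. By Sard's theorem we may assume that their zeros are isolated.
Truncate $\rho$ at $1$, and apply (\ref{eq:dual}) and proposition~\ref{prop:comp}.

Conversely, let $u$ be a ground state of finite energy. By uniform continuity
$\rho\to1$ at infinity, and the convergence is exponential by
lemma~\ref{lem:decay}. After conjugation, the degree is $n\ge0$. Outside a large
disc, both $u$ and the $n$-vortex can be written as
$(\rho e^{in\vartheta},n\nabla\vartheta-v)$, with $1-\rho$ and $v$ exponentially
small. Interpolating between them in a distant annulus, we see that
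$E(u;\R^2)\le E_n$. If $n=0$, then $u$ is the vacuum.

Let $n\ge1$. Then equality holds in (\ref{eq:dual}) for the maximizing $\theta$.
In particular $B=K(\rho)$. We cannot have $\theta=1$ a.e., since $B=s$ contradicts
(\ref{eq:beta}). The critical set of the analytic function $\rho^2$ has measure
zero. So the coarea formula, with equality in the isoperimetric and Cauchy-Schwarz
inequalities, shows the following for a.e.\ $t$ with $\theta(t)<1$: the set
$\{\rho<t\}$ is a disc, and $|\nabla\rho|$ is constant on its boundary.

Choose such a $t$ at which $K$ is differentiable, and centre the disc at the
origin. Then $\rho$, $B$ and their normal derivatives are constant on a circle. By
uniqueness in the analytic Cauchy problem for (\ref{eq:rB}), $\rho$ and $B$ are
radial near this circle. By analyticity they are radial everywhere.

Take $A$ to be a radial function times $\nabla\vartheta$. The equation
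$j=-\nabla^\perp B$ shows that near the circle, up to a constant phase,
$\psi=F(r)e^{il\vartheta}$ with $F$ real. By analyticity this holds everywhere, and
$l=n$. Replacing $F$ by $|F|$ gives a radial field of energy $E_n$. Hence $F$ does
not vanish for $r>0$, and $u$ is the $n$-vortex. $\Box$

\section{Ground states of infinite energy}\label{sec:inf}

From now on, $u$ is a ground state of infinite energy.

\subsection{Large normal regions}

\begin{prop}\label{prop:holes}
There are points $x_i\to\infty$ and a number $H$ such that $\psi(x_i+\cdot)\to0$
and $B(x_i+\cdot)\to H$, locally uniformly.
\end{prop}
{\em Proof:}
We may assume that $\psi\not\equiv0$, so that $|B|\le s$. Write $E(r)=E(u;D_r)$.
Then $E'(r)\le Cr$. We first show that, for large $r$,
\begin{equation}\label{eq:kin}
 \int_{D_r}|\nabla_A\psi|^2\le C\big(1+E'(r)+\sqrt{E(r)}\big).
\end{equation}

Let
\[
 Q=\int_{D_r}(2J+2sB)=\int_{D_r}B+\oint_{C_r}j\cdot\tau .
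\]
The first integrand is bounded by $Ce$. We may assume that $Q\ge0$. By
(\ref{eq:gH}) with $H=H_c$, and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:low}
 E(r)\ge H_cQ+\frac{1-\sqrt\lambda}{2}\int_{D_r}|\nabla_A\psi|^2
 +\frac{(Q-Cr-H_c\pi r^2)_+^2}{2\pi r^2}.
\end{equation}

To build a competitor, use lemma~\ref{lem:glue} to join $u$ to the vacuum on
$C_{r-1}$, at a cost $C(1+E'(r))$ in energy. Inside, spread a flux $2\pi k$
uniformly over the disc of radius $r_*=\min\{r-3,\sqrt{2|k|/H_c}\}$. Let $\psi=0$ in
this disc, and let $\psi$ rise to $e^{ik\vartheta}$ in the adjacent annulus of
width one. Choose the integer $k$ so that the competitor has charge zero. It then
has the same $Q$ as $u$, whence $|2\pi k-Q|\le C(1+E'(r))$. Minimality gives
\begin{equation}\label{eq:up}
 E(r)\le2\pi|k|H_c+\frac{(2\pi|k|-H_c\pi(r-3)^2)_+^2}{2\pi(r-3)^2}
 +C\big(1+E'(r)+\sqrt{|k|}\big).
\end{equation}
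The quadratic term in (\ref{eq:up}) exceeds that in (\ref{eq:low}) by at most $Cr$.
It vanishes unless $Q\ge cr^2$, and in that case $r\le C\sqrt{E(r)}$. This proves
(\ref{eq:kin}).

Multiply the first equation of (\ref{eq:sB}) by $s$ and integrate. This gives
\[
 \lambda\int_{D_r}\rho^2s^2\le\frac12\int_{D_r}|\nabla_A\psi|^2+CE'(r).
\]
Suppose that no sequence of translates of $\psi$ tends to zero locally uniformly.
Then there are $L$ and $\delta\in(0,\frac12)$ such that every disc of radius $L$
contains a point where $\rho\ge\delta$. If $\rho(x)<\frac12$, it follows that
$\int_{D_{L+1}(x)}\rho^2s^2\ge c$. By Fubini's theorem,
\[
 |\{\rho<\tfrac12\}\cap D_r|\le C\int_{D_{r+L+1}}\rho^2s^2 .
\]
Also $e\le\frac12|\nabla_A\psi|^2+4\rho^2s^2+{\bf 1}_{\{\rho<1/2\}}$. Combining
these bounds with (\ref{eq:kin}), we get
\[
 E(r)\le C\big(1+\sqrt{E(r)}+E'(r)+E(r+L+1)-E(r)\big).
\]
Since $E(r)\to\infty$, the first two terms can be absorbed. Integrating over
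$[r,r+1]$ gives $E(r)\le C(E(r+L+2)-E(r))$ for large $r$. So $E$ grows
exponentially, contradicting $E(r)\le Cr^2$.

Hence $\psi(x_i+\cdot)\to0$ for some sequence $x_i$. It tends to infinity because
$\psi$ is analytic and nonzero. Finally $|\nabla B|\le C\rho$, so along a
subsequence $B(x_i+\cdot)$ tends to a constant. $\Box$

\subsection{The external field}

After conjugation, $H\ge0$. The normal regions just found allow us to drop the
constraint on the flux.

\begin{prop}\label{prop:gibbs}
In every disc $D$, $u$ minimizes $\int_D(e-HB)$ among competitors of all charges.
Moreover $H\ge H_c$.
\end{prop}
{\em Proof:}
Let $u'$ be a competitor of charge $k$ in $D$. Fix $L$, and take $i$ so large that
$D_{L+1}(x_i)$ is disjoint from $D$. In polar coordinates $(r,\vartheta)$ about
$x_i$, define a competitor of charge $-k$ in $D_{L+1}(x_i)$ by
\[
 \big((r-L)_+e^{-ik\vartheta}\psi,\ \ A-k\min\{1,r^2/L^2\}\nabla\vartheta\big).
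\]
As $i\to\infty$, the change of energy in this disc tends to
$-2\pi kH+2\pi k^2/L^2$. The two modifications have total charge zero, so together
they are gauge equivalent to a perturbation of compact support. Letting
$i\to\infty$ and then $L\to\infty$, we get $E(u';D)-2\pi kH\ge E(u;D)$. This is the
first assertion.

In $D_L(x_i)$ the integral of $e-HB$ tends to $\frac12(H_c^2-H^2)\pi L^2$. By
lemma~\ref{lem:glue}, there is a competitor which is the vacuum in $D_{L-1}(x_i)$
and for which this integral is $O(L)$. Hence $H\ge H_c$. $\Box$

\medskip
If $\psi\equiv0$, we have now shown that $u$ is on the list of
theorem~\ref{thm:main}. {\em We assume from here on that $\psi\not\equiv0$.}

The curl terms in (\ref{eq:null}) and (\ref{eq:gH}) contribute gauge invariant
boundary integrals. So $u$ minimizes $\int_Dg_H$ among competitors of all charges.
If $H=H_c$, it also minimizes $\int_Dg$ among those with $\rho\le1$. Gluing in the
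normal state with field $H$ by lemma~\ref{lem:glue}, we obtain
\begin{equation}\label{eq:lin}
 \int_{D_r}g_H\le Cr\qquad(r\ge10).
\end{equation}

\subsection{Fields above $H_c$}

\begin{lemma}\label{lem:drop}
It is impossible that $\rho\to0$ and $B\to H$ at infinity.
\end{lemma}
{\em Proof:}
If so, then $\rho$, $\nabla_A\psi$ and $B-H$ decay exponentially, by
lemma~\ref{lem:decay}. Replace $\psi$ by $\min\{1,(|x|-r)_+\}\psi$. In $D_r$,
replace $A$ by a potential with the same trace and with constant curl. This
constant is $H+O(r^{-2})$. By (\ref{eq:upper}), the integral of $g_H$ over
$D_{r+1}$ for this competitor tends to zero as $r\to\infty$. So $g_H\equiv0$ for
$u$. Then $\rho$ is constant, and hence zero. $\Box$

\begin{prop}
$H=H_c$.
\end{prop}
{\em Proof:}
Suppose $H>H_c$. By (\ref{eq:gH}) and (\ref{eq:lin}), there are arbitrarily large
$r$ with $\oint_{C_r}(|\nabla_A\psi|^2+\rho^2)\le C$. For these radii, gluing in
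the normal state gives $\int_{D_r}g_H\le C$. Thus $\rho$ and $B-H$ are in
$L^2(\R^2)$, and they tend to zero by uniform continuity. This contradicts
lemma~\ref{lem:drop}. $\Box$

\section{The critical field, $H=H_c$}\label{sec:crit}

It remains to show that $u$ is a wall.

\subsection{Finiteness of the excess}

\begin{prop}\label{prop:excess}
There is a unit vector $\nu$ such that $\int_{\R^2}\xi_\nu<\infty$.
\end{prop}
{\em Proof:}
Write ${\cal G}(r)=\int_{D_r}g$. Integrating the first equation of (\ref{eq:sB}),
and using (\ref{eq:lin}), we get
$\int_{D_R}(|\nabla_A\psi|^2+s\rho^2)\le CR$. Call a radius $r$ {\em regular} if
\begin{equation}\label{eq:reg}
 \oint_{C_r}(|\nabla_A\psi|^2+s\rho^2)\le M .
\end{equation}
We fix $M$ so large that, for all large $R$, the irregular radii in $(0,R)$ have
measure at most $R/100$.

\medskip
{\em Step 1: a rough upper bound.}
Divide a regular circle into arcs of length between $1$ and $2$. As in
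lemma~\ref{lem:glue}, all but a bounded number of them are normal
($\rho\le\frac14$) or superconducting ($\rho\ge\frac34$). Call the others bad,
together with one further arc. Let $\ell(r)\le\pi r$ be the smaller of the total
lengths of the normal and of the superconducting arcs. We claim that along regular
radii
\begin{equation}\label{eq:rough}
 {\cal G}(r)\le\sigma\ell(r)+o(r).
\end{equation}

Cut off the wall profiles so that $f=0$ near $x_1=-L$, and $f=1$, $b=0$ near
$x_1=L$. The integral of $g$ across the truncated wall tends to $\sigma$ as
$L\to\infty$. Fill $D_{r-1-2L}$ with the majority phase, which is the vacuum or the
normal state with field $H_c$. Over the runs of majority arcs, continue this phase
up to $C_{r-1}$. Over the runs of minority arcs, place the truncated wall in the
annulus $r-1-2L<|x|<r-1$, with its profile in the radial direction. The curvature
changes $g$ by $O_L(1/r)$.

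On an arc, all traces with $\psi=0$ are gauge equivalent, and so are all traces of
the vacuum. Hence these pieces can be joined. Fill the boundedly many cells over
the bad arcs as in lemma~\ref{lem:glue}, at a cost $C(L)$. Then join $C_{r-1}$ to
$C_r$ by that lemma. Here $T\le C$ by (\ref{eq:reg}), because the phases agree off
the bad arcs. Letting $r\to\infty$ and then $L\to\infty$ proves (\ref{eq:rough}).

\medskip
{\em Step 2: circles with at most two transitions.}
Let $R$ be large and regular. By (\ref{eq:rough}), the radii in $(0,R)$ with
${\cal G}'(r)>\frac72\sigma$ have measure less than $0.9R$, because
$2\pi/7<0.9$. So there are arbitrarily large regular radii with
${\cal G}'(r)\le\frac72\sigma$. Call them {\em simple}.

Choose $\delta\in(0,\frac14)$ with $\Lambda(1-\delta)-\Lambda(\delta)>\frac78\sigma$.
Since $g\ge|\nabla\Lambda(\rho)|$, on a simple circle $\rho$ passes between
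$\delta$ and $1-\delta$ fewer than four times. So the circle splits into two arcs
$I_N$ and $I_S$, one of them possibly empty, with $\rho<1-\delta$ on $I_N$ and
$\rho>\delta$ on $I_S$. By (\ref{eq:reg}),
\begin{equation}\label{eq:arcs}
 \int_{I_N}\rho^2+\int_{I_S}(1-\rho)^2\le C .
\end{equation}
In particular $\ell(r)\le\min\{|I_N|,|I_S|\}+C$.

\medskip
{\em Step 3: one arc is short.}
Suppose that $\min\{|I_N|,|I_S|\}=o(r)$ along a sequence of simple radii. Then
${\cal G}(r)=o(r)$ along this sequence, by (\ref{eq:rough}). So there are regular
radii $r'\in(r/2,r)$ with ${\cal G}'(r')<\sigma$. On these circles $\rho$ does not
pass between $\delta$ and $1-\delta$ at all, and (\ref{eq:arcs}) holds with one arc
empty. Gluing in a pure phase gives ${\cal G}(r')\le C$. Thus $g$ is integrable,
and so is $\xi_\nu\le2g$ for every $\nu$.

\medskip
{\em Step 4: both arcs are long.}
Otherwise $\min\{|I_N|,|I_S|\}\ge cr$ for all large simple radii. Let $d$ be the
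length of the chord separating the two arcs, and let $\nu_r$ be its unit normal
pointing towards $I_S$. The chord meets the circle at an angle bounded away from
zero. Place in $D_{r-1}$ the wall with normal $\nu_r$, centred on this chord.

The wall converges exponentially to its limits. So its integral of $g$ is at most
$\sigma d+C$, and by (\ref{eq:reg}) and (\ref{eq:arcs}) it can be joined to $u$
with $T\le C$. Hence ${\cal G}(r)\le\sigma d+C$.

On the other hand $\Lambda(\rho)\le C\rho^2$ and
$\sigma-\Lambda(\rho)\le C(1-\rho)^2$. So (\ref{eq:arcs}) and the divergence
theorem give
\[
 \int_{D_r}\nu_r\cdot\nabla\Lambda(\rho)=\sigma d+O(1).
\]
Therefore $\int_{D_r}\xi_{\nu_r}\le C$. Pass to a subsequence along which
$\nu_r\to\nu$, and apply Fatou's lemma. $\Box$

\medskip
We rotate the coordinates so that $\nu=e_1$, and write $\xi=\xi_{e_1}$.

\subsection{The shape of the interface}

By (\ref{eq:xi}), a solution with $\xi=0$ satisfies
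\[
 \nabla\rho=f'(f^{-1}(\rho))\,e_1,\qquad j=\theta\rho\nabla^\perp\rho
\]
wherever $0<\rho<1$. If this set is not empty, the solution is a translate of the
wall. Proposition~\ref{prop:excess} therefore implies:
\begin{quote}
$(*)$ every limit of translates of $u$ along points tending to infinity is the
vacuum, the normal state with field $H_c$, or a translate of the wall.
\end{quote}

Let $Z=\{\rho=\frac12\}$. If $Z$ were bounded, $(*)$ would show that $u$ tends at
infinity to one of the two pure phases. The normal phase is excluded by
lemma~\ref{lem:drop}. The vacuum would give finite energy, by
lemma~\ref{lem:decay}. So $Z$ is unbounded.

\begin{lemma}\label{lem:graph}
There is a Lipschitz function $a:\R\to\R$ such that $Z$ coincides with the graph
$x_1=a(x_2)$ outside a compact set, and $a(L)-a(-L)=o(\sqrt L)$ as $L\to\infty$.
With $t=x_1-a(x_2)$,
\begin{equation}\label{eq:tails}
\begin{array}{ll}
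 s+|B|+|\nabla_A\psi|\le Ce^{-ct}&\quad\mbox{for }t\ge0,\\[2pt]
 \rho+|B-H_c|+|\nabla_A\psi|\le Ce^{ct}&\quad\mbox{for }t\le0 .
\end{array}
\end{equation}
\end{lemma}
{\em Proof:}
By $(*)$ there is $R$ such that $\partial_1\rho>|\partial_2\rho|$ at all points of
$Z$ outside the square $[-R,R]^2$. There $Z$ is locally a graph over $x_2$ with
slope at most one. A horizontal line missing the square meets $Z$ at most once,
since $\rho$ increases at each crossing. So over each of the half-lines $x_2>R$ and
$x_2<-R$, the set $Z$ is either empty or a single graph.

A point of $Z$ with $|x_2|\le R$ and $|x_1|>4R$ can be followed along $Z$ up to the
line $x_2=2R$. Hence $Z$ is bounded in every horizontal strip of finite height. As
$Z$ is unbounded, one of the two graphs is present. By connectedness, in every such
strip $\rho>\frac12$ far to the right and $\rho<\frac12$ far to the left. So the
other graph is present too. Join the two graphs to define $a$.

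We have $\dist(x,Z)\ge c|t|-C$. By $(*)$, $u$ tends to the vacuum as $t\to+\infty$
and to the normal state with field $H_c$ as $t\to-\infty$, uniformly in $x_2$. Now
(\ref{eq:tails}) follows from lemma~\ref{lem:decay}.

Let $\chi$ be smooth, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac34,1]$. Put
\[
 \tilde a(x_2)=\int_\R\big({\bf 1}_{\{x_1>0\}}-\chi(\rho)\big)\,dx_1 .
\]
By (\ref{eq:tails}), $\tilde a-a$ is bounded, and the set
$\{\frac14\le\rho\le\frac34\}$ has bounded length on each horizontal line. On this
set $|\partial_2\rho|^2\le C\xi$. Hence $|\tilde a'|^2\le C\int\xi\,dx_1$, and
$\tilde a'\in L^2(\R)$. This gives $\tilde a(L)-\tilde a(-L)=o(\sqrt L)$. $\Box$

\subsection{Completion of the proof}

We show that $\xi\equiv0$, by replacing a long piece of the interface with a
straight one.

Use the gauge in which $A_1=0$, $A_2=-\int_{x_1}^\infty B\,dx_1$, and $\psi\to1$ as
$x_1\to+\infty$. It exists by (\ref{eq:tails}), and the wall is already in this
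gauge. We have
\begin{equation}\label{eq:axial}
 |\psi-1|+|\nabla\psi|+|A|\le Ce^{-ct}\quad(t\ge C),\qquad
 |A|\le C(1+|t|)\quad\mbox{everywhere}.
\end{equation}
By $(*)$ and these bounds, the translates of $u$ by $(a(\pm L),\pm L)$ converge to
the wall in $C^1_{loc}$, in this gauge, as $L\to\infty$.

Let $\alpha$ be the affine function with $\alpha(\pm L)=a(\pm L)$. By
lemma~\ref{lem:graph}, $L\alpha'^2\to0$. Consider the sheared wall
\[
 w_L=\Big(f\big(x_1-\alpha(x_2)\big),\ \big(0,-b(x_1-\alpha(x_2))\big)\Big).
\]
Its magnetic field is $h(x_1-\alpha)$, and its excess density is
$\frac12\alpha'^2f'^2$. So its excess in the strip $\Sigma_L=\{|x_2|<L\}$ tends to
zero.

Let $\eta(x_2)=\min\{1,(L-|x_2|)_+\}$ and $u_L=\eta w_L+(1-\eta)u$. Since $A_1=0$
for both fields, the magnetic field of $u_L$ is the same convex combination of
their magnetic fields. Consider the two strips $L-1<|x_2|<L$. After translation,
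$u_L$ converges on each of them to the wall in $C^1_{loc}$, so its excess density
tends to zero pointwise. By (\ref{eq:upper}), (\ref{eq:tails}) and
(\ref{eq:axial}), this density is bounded by $Ce^{-c|t|}$. Therefore
\begin{equation}\label{eq:small}
 \int_{\Sigma_L}\xi(u_L)\longrightarrow0\qquad(L\to\infty).
\end{equation}

The perturbation $u_L-u$ does not yet have compact support. Fix $L$, let $\zeta$ be
a smooth cutoff equal to one near the origin, and put
\[
 u_{L,R}=u+\zeta(x_1/R)(u_L-u).
\]
On $\Sigma_L$ the difference between the potentials $A_2$ of $u_L$ and of $u$ is
bounded, because both magnetic fields tend exponentially to $H_c$ on the left. So
the cutoff adds $O(1/R)$ to the magnetic field, on a set of area $O(R)$. All its
other effects are exponentially small. By (\ref{eq:upper}),
\[
 \lim_{R\to\infty}\int_{\Sigma_L}\xi(u_{L,R})=\int_{\Sigma_L}\xi(u_L).
\]
Since $\xi-e$ is a divergence, minimality gives
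$\int_{\Sigma_L}\xi(u)\le\int_{\Sigma_L}\xi(u_{L,R})$. With (\ref{eq:small}) we
conclude that $\xi(u)\equiv0$. As $Z$ is not empty, $u$ is a translate of the wall.

Together with propositions~\ref{prop:easy}, \ref{prop:fin} and~\ref{prop:gibbs},
this proves theorem~\ref{thm:main}. $\Box$

\medskip
{\em Proof of corollary~\ref{cor:local}:}
Suppose that it fails for minimizers $u_i$ in $D_{R_i}$, with $R_i\to\infty$. By
elliptic estimates, a subsequence converges in $C^\infty_{loc}$, in suitable
gauges, to an entire solution $u$. For smooth $\varphi$ with compact support, the
inequality $E(u_i+\varphi)\ge E(u_i)$ passes to the limit. So $u$ is a ground state,
and theorem~\ref{thm:main} gives a contradiction. $\Box$

\end{document}
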